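\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\bs}{\backslash}

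\title[Non-uniform homogeneous actions]
{Non-uniform homogeneous actions on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Lambda$ be an irreducible non-uniform arithmetic lattice in a semisimple
group $H$, and let $G\neq\{1\}$ be a connected normal subgroup. We show that
the action of $G$ on $\Lambda\bs H$ extends to a volume-preserving analytic
action on a closed manifold if and only if $G\ne H$. It follows that every
linear simple Lie group of higher rank, and each of its lattices, has a
mixing volume-preserving action on a closed manifold which is not measurably
isomorphic to any action from Zimmer's list.
\end{abstract}

\maketitle

\section{Introduction}

The Zimmer program seeks to classify the volume-preserving actions on closed
manifolds of simple Lie groups of higher rank and of their lattices. In
\cite{Z} Zimmer listed the basic examples: isometric actions, automorphisms of
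nilmanifolds, and translations on the quotient of a Lie group by a
\emph{cocompact} lattice. He asked whether all ergodic actions are built from
these (see also \cite{F1}, Section 2.2). Katok and Lewis \cite{KL} showed that
the answer is negative up to smooth conjugacy, and further examples were given
by Benveniste \cite{Be} and Fisher \cite{F2}. These examples are made from the
basic ones by cutting and pasting along sets of measure zero. They leave open
whether Zimmer's list is complete up to measurable isomorphism.

On the positive side, compact homogeneous models have been obtained under
hypotheses of hyperbolicity (see \cite{DSVX}). Recently Rodriguez Hertz and
Wang \cite{RW} gave a homogeneous description of analytic lattice actions with
an ergodic volume, valid on an open set of full volume. An open subset of a
closed manifold need not be compact, and so one has to ask whether the
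quotients by \emph{non-uniform} lattices must be added to the list. This is the
problem we treat.

Let $H$ be a connected Lie group and $\Lambda\subset H$ a non-uniform lattice.
A subgroup $G\subset H$ acts on $X=\Lambda\bs H$ by right translations and
preserves the Haar measure.

\begin{definition}
A \emph{compactification} of the $G$-space $X$ is a closed connected manifold
$M$ with a smooth action of $G$, together with an equivariant diffeomorphism of
$X$ onto an open subset whose complement has measure zero, such that the Haar
measure extends to a smooth nowhere vanishing density on $M$.
\end{definition}

There is an elementary obstruction. A unipotent flow on
$\SL_n(\Z)\bs\SL_n(\R)$ has arbitrarily short periodic orbits, and this cannot
happen on a closed manifold. The compactification of Borel and Serre \cite{BS},
which Borel and Ji \cite{BJ} carried over to $\Lambda\bs H$, is equivariant for
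a maximal compact subgroup, but unipotent flows have unbounded speed near its
boundary. For normal subgroups we can nevertheless decide the question.

\begin{theorem}\label{main}
Let $X=\Lambda\bs H$ be of arithmetic type and let $G\neq\{1\}$ be a connected
normal subgroup of $H$. The $G$-space $X$ has a compactification if and only if
$G\neq H$. In that case it has one which is real analytic and on which $G$ acts
locally freely.
\end{theorem}

For instance, the action of the first factor on
$$\SL_n(\Z[\sqrt2])\bs\big(\SL_n(\R)\times\SL_n(\R)\big)$$
extends to a closed manifold. From Theorem \ref{main} we derive that Zimmer's
list is incomplete also in the measurable sense.

\begin{theorem}\label{exotic}
Let $G$ be a connected linear simple Lie group of real rank at least two. There
is a closed connected analytic manifold $M$ of dimension $3\dim G$ with a mixing
analytic action of $G$, which preserves an analytic volume form and has the
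following property. If $\Gamma$ is $G$ or a lattice in $G$, then the action of
$\Gamma$ on $M$ is disjoint from every compact affine action of $\Gamma$. In
particular, it is not measurably isomorphic to a standard action.
\end{theorem}

The terms in the two theorems have the following meaning.

\begin{definition}\label{terms}
\begin{enumerate}
\item $X$ is of \emph{arithmetic type} if there are a number field $k$ and a
connected, simply connected, absolutely almost simple, isotropic $k$-group $\bH$
such that $H=\bH(k\otimes_\Q\R)$ and $\Lambda\subset\bH(k)$ is an arithmetic
subgroup.
\item Let $H_1$ be a simply connected Lie group, $\Lambda_1$ a discrete
cocompact subgroup and $X_1=\Lambda_1\bs H_1$. An action of $\Gamma$ on $X_1$ is
\emph{compact affine} if each element lifts to a map $x\mapsto x_0\phi(x)$ with
$x_0\in H_1$ and $\phi\in\Aut(H_1)$. An action is \emph{standard} if it is an
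isometric extension of the quotient of a compact affine action by a commuting
compact group of affine maps.
\item The action on $M$ is \emph{disjoint} from that on $X_1$ if every
$\Gamma$-invariant probability measure on $X_1\times M$ which projects to the
normalized volume on $M$ is a product measure.
\end{enumerate}
\end{definition}

By the arithmeticity theorem of Margulis \cite{Ma}, (1) covers, up to isogeny
and commensurability, all irreducible non-uniform lattices in semisimple groups
with at least two simple factors and no compact factor. The standard actions
are the generalized quasi-affine actions of \cite{F1}, Section 2.2, over a
compact base. Our actions are homogeneous on an open set of full volume. They
do not contradict a classification by homogeneous spaces of finite volume;
they show that no such classification can be restricted to compact ones.

The implication `\emph{if\/}' of Theorem \ref{main} is proved in Sections
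\ref{S:geod}--\ref{S:closed}. We write $H=G\times L$ and attach a boundary to
the factor $L$ alone, so that the action of $G$ extends for a trivial reason.
The idea is visible for $\bH=\SL_2$ over a real quadratic field. In the usual
coordinates $(x,y,\vartheta)$ on $L=\SL_2(\R)$, and with $t=1/y$, the Haar
measure is $dx\,dt\,d\vartheta$. The triangular group acts by
$(x,t)\mapsto(a^2x+b,a^{-2}t)$, and this extends to $t=0$. The stabilizer of
the cusp in $\Lambda$ does not act properly on the extended space. It does act
properly on the product with $G$, because a unit which is bounded at one place
is bounded at the other.

We use several known devices. The geodesic action and the gluing of corners are
those of \cite{BS}. A power of the radial coordinate was used in \cite{KL} to
make a volume form non-degenerate, and the corners are closed up by collapsing
spheres as in \cite{DJ} and \cite{Le}. The new point is that the geodesic
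action can be confined to some of the archimedean places without loss of
properness or compactness.

The implication `\emph{only if\/}' is Proposition \ref{obstruction}.
Theorem \ref{exotic} is deduced in Section \ref{S:exotic} from Ratner's
theorem. We also obtain closed manifolds with an engaging action whose
fundamental group is a non-uniform lattice (Corollary \ref{pi1}).

\section{Notation}\label{S:notation}

Let $k$, $\bH$, $H$ and $\Lambda$ be as in Definition \ref{terms}(1). Let $V$ be
the set of archimedean places of $k$, and let $|\cdot|_v$ be the normalized
absolute values (the square of the usual one if $v$ is complex). The group
$H=\prod_{v\in V}\bH(k_v)$ is connected and has no compact factors, and
$\Lambda$ is an irreducible non-uniform lattice. By the theorem of Howe and
Moore \cite{HM}, every non-compact closed subgroup of $H$ is mixing on $X$.

Until the end of Section \ref{S:closed} we fix a partition $V=V_1\sqcup V_2$
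into non-empty sets and put
$$G=\prod_{v\in V_1}\bH(k_v),\qquad L=\prod_{v\in V_2}\bH(k_v),\qquad
\ell=\sum_{v\in V_2}[k_v:\R].$$
Every connected normal subgroup other than $\{1\}$ and $H$ is such a $G$. The
group $\bH(k)$ embeds in each of $G$, $L$ and $H$.

Let $\bS$ be a maximal $k$-split torus, of dimension $r\ge1$. Let
$\bP\supset\bS$ be a minimal parabolic $k$-subgroup and $\Delta$ the set of
simple $k$-roots. For $I\subset\Delta$ let $\bP_I\supset\bP$ be the parabolic
subgroup whose Levi factor has the simple roots $\Delta\setminus I$. Thus
$$\bP_\Delta=\bP,\qquad\bP_\emptyset=\bH,\qquad\bP_I\cap\bP_J=\bP_{I\cup J}.$$
We write $\hf_k$ for the Lie algebra of $\bH$ over $k$, and
$\nf_I\subset\hf_k$ for that of the unipotent radical of $\bP_I$. The normalizer
of $\nf_I$ is $\bP_I$. We put $P_I=\prod_{v\in V_2}\bP_I(k_v)\subset L$ and
$P=P_\Delta$.

Each $\bS(k_v)\simeq(k_v^\times)^r$ contains the group $\R_+^r$. We choose a
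Cartan involution of $\bH(k_v)$ which acts on this group by inversion. In this
way we get maximal compact subgroups $K_H\subset H$ and $K=K_H\cap L\subset L$.
Let $A\subset L$ be the copy of $\R_+^r$ which is diagonal over the places in
$V_2$. The simple roots identify $A$ with $\R_+^\Delta$, and we set
$$A_I=\{a\in A\mid\alpha(a)=1\text{ for }\alpha\notin I\},\qquad
A^t=\{a\in A\mid\alpha(a)\geq t\text{ for }\alpha\in\Delta\}.$$
We have $L=PK$. The Cartan involution carries $P_I$ to the opposite parabolic
subgroup, and therefore
\begin{equation}\label{commute}
K\cap P_I\ \text{ centralizes }\ A_I .
\end{equation}

The next lemma says that the cusps of $X$ can be reached by moving in $L$ only.

\begin{lemma}\label{Siegel}
There are a finite set $\Xi\subset\bH(k)$, a compact set
$\omega\subset\bP(k\otimes\R)$ and $t>0$ such that $H=\Lambda\,\Xi\,\omega A^tK_H$.
\end{lemma}

\begin{proof}
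Let $P^1$ be the group of all $p\in\bP(k\otimes\R)$ with
$\prod_{v\in V}|\chi(p)|_v=1$ for every $k$-character $\chi$ of $\bP$. Let
$\tilde A\subset H$ be the copy of $\R^r_+$ which is diagonal over all of $V$.
We need two facts of reduction theory (see \cite{Bo}, Sections 8 and 12--15,
applied to the restriction of scalars of $\bH$). The first is that
$H=\Lambda\,\Xi\,P^1\tilde A^sK_H$ for some finite $\Xi\subset\bH(k)$ and some
$s>0$. The second is that $\gamma^{-1}\Lambda\gamma\cap P^1$ is cocompact in
$P^1$ for each $\gamma\in\bH(k)$.

For $b\in\R_+^r$, the element $b$ of $\tilde A$ and the element
$b^{[k:\Q]/\ell}$ of $A$ differ by an element of $P^1$. Hence
$P^1\tilde A^s=P^1A^t$ for some $t>0$. By the second fact there is a compact
$\omega\subset P^1$ with $\Lambda\gamma P^1=\Lambda\gamma\omega$ for all
$\gamma\in\Xi$.
\end{proof}

\section{The geodesic action}\label{S:geod}

For $g=pc\in L$ with $p\in P$ and $c\in K$, and for $a\in A$, we put
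$$g\bullet a=pac.$$
By (\ref{commute}) this is well defined. It is an analytic action of $A$ on $L$
which commutes with right multiplication by $K$. The determinant of $\Ad(a)$ on
the real Lie algebra of $P$ has the form
$$\delta(a)=\prod_{\alpha\in\Delta}\alpha(a)^{m_\alpha},\qquad m_\alpha>0.$$

Let $\F$ be $\R$, $\C$ or $\Hq$, let $d=\dim_\R\F$, and let $\F^1$ be the group
of elements of norm one. We assume that we are given an embedding
\begin{equation}\label{sphere}
(\F^1)^\Delta\hookrightarrow K.
\end{equation}
For $\F=\R$ there always is one, since the finite subgroup $\{\pm1\}^r$ of
$\bS(k_v)$, $v\in V_2$, is conjugate to a subgroup of $K$.

Let $D=(\F^\times)^\Delta$. For $z\in D$ define $a(z)\in A$ and $c(z)\in K$ by
\begin{equation}\label{a(z)}
\alpha(a(z))^{-m_\alpha}=|z_\alpha|^d,\qquad c(z)=(z_\alpha/|z_\alpha|)_{\alpha\in\Delta}.
\end{equation}
Then
$$g\bullet z=(g\bullet a(z))\,c(z)$$
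is an analytic right action of $D$ on $L$. Let $D_I\simeq(\F^\times)^I$ be the
subgroup where $z_\alpha=1$ for $\alpha\notin I$. Note that $a(D_I)=A_I$.

\begin{lemma}\label{geod}
\begin{enumerate}
\item The action of $D$ is free and proper.
\item The action of $D_I$ commutes with left multiplication by $P_I$.
\item The element $z\in D$ multiplies the Haar measure of subsets of $L$ by
$\prod_\alpha|z_\alpha|^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define a homomorphism $\mathrm{h}:P\to A$ by requiring
$\chi(\mathrm{h}(p))^\ell=\prod_{v\in V_2}|\chi(p)|_v$ for all $k$-characters
$\chi$ of $\bP$. It is the identity on $A$ and is trivial on $K\cap P$. Hence it
extends to a continuous right $K$-invariant map $L\to A$, and
$\mathrm{h}(g\bullet z)=\mathrm{h}(g)a(z)$. Since $K$ is compact and acts
freely, (1) follows.

Let $q\in P_I$, $g=pc$ and $a\in A_I$. Write $qp=p'c'$ with $p'\in P$ and
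$c'\in K\cap P_I$. By (\ref{commute}),
$$(qg)\bullet a=p'ac'c=p'c'ac=q(g\bullet a).$$
This gives (2).

The Haar measure of $L$ is the image of the product of a left Haar measure of
$P$ and a Haar measure of $K$. Right multiplication by $a$ multiplies the left
Haar measure of subsets of $P$ by $\delta(a)^{-1}$. Now (3) follows from
(\ref{a(z)}).
\end{proof}

\section{A partial compactification of $L$}\label{S:Y}

For $I\subset\Delta$ let
$$Y_I=L\times_{D_I}\F^I$$
be the quotient of $L\times\F^I$ by the relation
$(g\bullet z,\zeta)\sim(g,z\zeta)$, $z\in D_I$. By Lemma \ref{geod}(1) it is an
analytic vector bundle over $L/D_I$, and in particular a Hausdorff manifold.
By Lemma \ref{geod}(2) the group $P_I$ acts analytically on it, by
$p[g,\zeta]=[pg,\zeta]$.

The \emph{type} of $y=[g,\zeta]$ is the set
$I(y)=\{\alpha\mid\zeta_\alpha=0\}$. It is preserved by $P_I$. For $J\subset I$
the map $[g,\zeta]\mapsto[g,(\zeta,1)]$ identifies $Y_J$ with the open set
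$\{y\in Y_I\mid I(y)\subset J\}$, compatibly with the actions of
$P_I\subset P_J$. We thus regard all $Y_I$ as open subsets of $Y_\Delta$. The
set $Y_\emptyset=L$ is dense, and $[g,z]=g\bullet z$ for $z\in D$.

\begin{lemma}\label{density}
The Haar measure of $L$ extends to a nowhere vanishing analytic density on
$Y_\Delta$. Its restriction to $Y_I$ is invariant under $P_I$.
\end{lemma}

\begin{proof}
A local analytic section $s$ of $L\to L/D$ gives coordinates
$(u,\zeta)\mapsto[s(u),\zeta]$ on $Y_\Delta$. For $\zeta\in D$ write the Haar
measure as $f(u,\zeta)\,du\,d\zeta$, where $d\zeta$ is the Lebesgue measure of
$\F^\Delta$. In these coordinates $z\in D$ acts by $\zeta\mapsto\zeta z$, which
multiplies $d\zeta$ by $\prod|z_\alpha|^d$. By Lemma \ref{geod}(3) the positive
analytic function $f$ is therefore independent of $\zeta$. The invariance holds
on $L$, and hence by continuity on $Y_I$.
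\end{proof}

We now glue together the translates of $Y_\Delta$ by $\bH(k)$. Let $Y$ be the
quotient of $\bH(k)\times Y_\Delta$ by the equivalence relation
$$(\gamma p,y)\sim(\gamma,py)\qquad(p\in\bP_{I(y)}(k)).$$
We write $\gamma y$ for the class of $(\gamma,y)$.

\begin{lemma}\label{charts}
The maps $y\mapsto\gamma y$, $\gamma\in\bH(k)$, are open embeddings for a
unique structure on $Y$ of a second countable, possibly non-Hausdorff, analytic
manifold. It contains $L$ as an open dense subset. The left action of $\bH(k)$
on $L$ extends to an analytic action on $Y$, and the Haar measure extends to an
invariant nowhere vanishing analytic density.
\end{lemma}

\begin{proof}
Each of the countably many maps $y\mapsto\gamma y$ is injective. Given
$\gamma$ and $\gamma'$, let $p=\gamma'^{-1}\gamma$ and let $I$ be the largest set
with $p\in\bP_I(k)$. Then $\gamma y\in\gamma'Y_\Delta$ if and only if
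$I(y)\subset I$. Hence the transition map is the analytic automorphism $p$ of
the open set $Y_I$, and it preserves the density of Lemma \ref{density}.
Finally, $(\gamma,g)\sim(1,\gamma g)$ for $g\in L$.
\end{proof}

It will follow from the next section that $Y$ is Hausdorff. The type is well
defined on $Y$ and is invariant under $\bH(k)$. The complement of $L$ is the
union of the $r$ closed submanifolds $\{y\mid\alpha\in I(y)\}$, which have
codimension $d$ and meet transversally.

\section{Proper normal subgroups admit compactifications}\label{S:closed}

The group $\bH(k)$ acts diagonally on $G\times Y$, which contains $H=G\times L$
as an open dense subset. We shall show that
$$M=\Lambda\bs(G\times Y)$$
is a closed manifold. The main step is the following.

\begin{lemma}\label{proper}
Let $h_n\in H$ and $\lambda_n\in\Lambda$, and assume that $h_n\to\xi$ and
$\lambda_nh_n\to\xi'$ in $G\times Y$. Then $(\lambda_n)$ has a constant
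subsequence, and its value $\lambda$ satisfies $\lambda\xi=\xi'$.
\end{lemma}

\begin{proof}
Write $\xi=\gamma(g,y)$ and $\xi'=\gamma'(g',y')$, where
$\gamma,\gamma'\in\bH(k)$ and where $y,y'\in Y_\Delta$ have types $I$ and $I'$.
Put
$$x_n=\gamma^{-1}h_n,\qquad\eta_n=\gamma'^{-1}\lambda_n\gamma,\qquad x_n'=\eta_nx_n.$$
Then $x_n\to(g,y)$ in $G\times Y_I$ and $x'_n\to(g',y')$ in $G\times Y_{I'}$.
Using a local section of $L\to L/D_I$ we can write
\begin{equation}\label{xn}
x_n=(g_n,\,l_n\bullet z_n),
\end{equation}
where $g_n\in G$ and $l_n\in L$ are bounded, and where $z_n\in D_I$ tends to $0$
in $\F^I$. With $a_n=a(z_n)\in A_I$ it follows that
\begin{equation}\label{xn2}
x_n=p_na_nb_n,\qquad\alpha(a_n)\to\infty\quad(\alpha\in I),
\end{equation}
where $p_n\in P$ and $b_n\in H$ are bounded. We may assume that
$\alpha(a_n)\geq1$ for all $\alpha$ and $n$. The same holds for $x'_n$, and we
mark the corresponding data with a prime.

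We first recover $\bP_I$ from the sequence $x_n$. Choose a $k$-basis of $\hf_k$
consisting of weight vectors for $\bS$. For $Z\in\hf_k\otimes k_v$ with
coordinates $Z_i$ let $\|Z\|_v=\max_i|Z_i|_v$. For $x\in H$ and $Z\in\hf_k$ put
$$N_x(Z)=\prod_{v\in V}\|\Ad(x_v)^{-1}Z\|_v.$$
Then $N_{\eta x}(\Ad(\eta)Z)=N_x(Z)$ for $\eta\in\bH(k)$.

\begin{lemma}\label{height}
If $Z\in\nf_I$, then $N_{x_n}(Z)\to0$. If $\mathcal L\subset\hf_k$ is a finitely
generated additive subgroup, then $N_{x_n}(Z)$ is bounded below by a positive
constant, uniformly in $n$ and in $Z\in\mathcal L\setminus\nf_I$.
\end{lemma}

\begin{proof}
Let $\hf_k^j$ be the sum of the weight spaces for the weights
$\sum n_\alpha\alpha$ with $\sum_{\alpha\in I}n_\alpha=j$. Then
$\nf_I=\bigoplus_{j>0}\hf_k^j$, and $\bP$ preserves each of the spaces
$\bigoplus_{i\geq j}\hf^i_k$. At the places in $V_2$ the operators
$\Ad(a_n)^{-1}$ tend to zero on $\nf_I$. The first statement thus follows from
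(\ref{xn2}).

Let $Z\notin\nf_I$ and let $Z^j$ be its non-zero component of lowest degree, so
that $j\le0$. The elements $p_n^{\pm1}$ act boundedly on the graded quotient of
degree $j$, and $\Ad(a_n)^{-1}$ is diagonal on $\hf_k^j$ with entries $\geq1$.
Hence there is $\epsilon>0$, independent of $n$ and $Z$, with
$$\|\Ad(x_{n,v})^{-1}Z\|_v\geq\epsilon\|Z^j\|_v\qquad(v\in V).$$
There is an integer $m\geq1$ such that the elements of $\mathcal L$ have their
coordinates in $m^{-1}\mathcal O_k$. If $Z\in\mathcal L$, the norm from $k$ to
$\Q$ of a non-zero coordinate of $Z^j$ then gives
$\prod_v\|Z^j\|_v\geq m^{-[k:\Q]}$.
\end{proof}

We return to Lemma \ref{proper}. Let $Z$ run through a basis of $\nf_I$. Since
$\Lambda$ is arithmetic, all the vectors $\Ad(\eta_n)Z$ lie in one finitely
generated subgroup of $\hf_k$. Moreover
$$N_{x'_n}(\Ad(\eta_n)Z)=N_{x_n}(Z)\to0.$$
By Lemma \ref{height}, applied to $x_n'$, we have
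$\Ad(\eta_n)\nf_I\subset\nf_{I'}$ for large $n$. The opposite inclusion holds by
symmetry, and so $\eta_n\bP_I\eta_n^{-1}=\bP_{I'}$. Conjugate standard parabolic
subgroups are equal, and each is its own normalizer. After discarding finitely
many terms we thus have
$$I'=I,\qquad\eta_n\in\bP_I(k).$$

We show next that $\eta_n$ is bounded in $H$. Its component in $G$ is
$g'_ng_n^{-1}$, which is bounded. For the component in $L$ we get from
(\ref{xn}) and Lemma \ref{geod}(2) that
$\eta_nl_n=l_n'\bullet(z'_nz_n^{-1})$. This component is therefore of the form
$$p_n'\,(a_n'a_n^{-1})\,q_n,$$
where $q_n$ is bounded and necessarily belongs to $P_I$. Let $\chi$ be a
$k$-character of $\bP_I$. The elements $\eta_n$ lie in a single coset of the
arithmetic group $\gamma^{-1}\Lambda\gamma\cap\bP_I(k)$, on which the values of
$\chi$ are units. Hence $\prod_{v\in V}|\chi(\eta_n)|_v$ does not depend on $n$.
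It follows that $\chi(a'_na_n^{-1})$ stays in a compact subset of $\R_+$. The
$k$-characters of $\bP_I$ span the dual of the Lie algebra of $A_I$, so
$a_n'a_n^{-1}$ is bounded, and then so is $\eta_n$.

The set $\gamma'^{-1}\Lambda\gamma$ is closed and discrete in $H$. Hence
$\eta_n$ is equal to a fixed $\eta\in\bP_I(k)$ along a subsequence. As $\eta$
acts continuously on the Hausdorff space $G\times Y_I$, we conclude that
$\eta(g,y)=(g',y')$. This means that $\lambda\xi=\xi'$ for
$\lambda=\gamma'\eta\gamma^{-1}$.
\end{proof}

The next result contains the implication `if' of Theorem \ref{main}.

\begin{prop}\label{closed}
Assume {\rm(\ref{sphere})}. Then $M=\Lambda\bs(G\times Y)$ is an analytic
compactification of the $G$-space $X$, and $G$ acts locally freely on it. The
set $M\setminus X$ is a union of $r$ closed submanifolds of codimension $d$. If
$d\geq2$, the invariant density comes from a volume form.
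\end{prop}

\begin{proof}
Suppose that two points of $G\times Y$ cannot be separated. Since $H$ is dense,
some sequence in $H$ converges to both, and Lemma \ref{proper} with
$\lambda_n=1$ shows that they are equal. Thus $G\times Y$ is Hausdorff.

Suppose that $\xi_n\to\xi$ and $\lambda_n\xi_n\to\xi'$ in $G\times Y$. Since
$H$ is dense and each $\lambda_n$ is continuous, we can replace $\xi_n$ by
points of $H$ without changing the two limits. By Lemma \ref{proper} the action
of $\Lambda$ is therefore properly discontinuous. It is free, because it is free
on $G$. Hence $M$ is a Hausdorff analytic manifold without boundary, and $X$ is
open and dense in it. In particular $M$ is connected.

To see that $M$ is compact, consider the set $\omega A^tK_H$ of Lemma
\ref{Siegel}. Its projection to $G$ is bounded. Its projection to $L$ consists
of points
$$pac=(pc)\bullet a=\big[\,pc,\ (\alpha(a)^{-m_\alpha/d})_{\alpha\in\Delta}\big],$$
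where $p\in P$ is bounded, $c\in K$ and $a\in A^t$. Both entries of the bracket
are bounded. Hence $\Xi\,\omega A^tK_H$ lies in a compact subset of $G\times Y$.
The image of that subset in $M$ is closed and contains $X$, so it is all of $M$.

The group $G$ acts on $G\times Y$ by right multiplication in the first factor.
This action is analytic and free, and it commutes with $\Lambda$. Both groups
preserve the product of the Haar measure of $G$ with the density of Lemma
\ref{charts}. The action and the density thus descend to $M$, and they extend
the given ones on $X$. The description of $M\setminus X$ comes from that of
$Y\setminus L$. If $d\geq2$, an orientation of the parallelizable manifold $X$
extends to $M$.
\end{proof}

An action of a connected group is called \emph{engaging} if it loses no
ergodicity in finite covers. For such actions in higher rank, Lubotzky and
Zimmer \cite{LZ} found arithmetic lattices in the linear images of the
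fundamental group. We can now see that these lattices need not be cocompact,
even on a closed manifold.

\begin{cor}\label{pi1}
Let $n\geq2$ and let $k$ be totally imaginary of degree at least $6$. There is
a closed analytic manifold with fundamental group $\SL_n(\mathcal O_k)$ on which
$\SL_n(\C)$ acts analytically, preserving a volume form. The action is mixing on
every connected finite cover.
\end{cor}

\begin{proof}
Take $\bH=\SL_n$ and $\Lambda=\SL_n(\mathcal O_k)$, and let $V_1$ consist of one
place. Then $K\supset\SU(n)\times\SU(n)\supset\SU(2)^{n-1}$, so (\ref{sphere})
holds with $\F=\Hq$. As $M\setminus X$ has codimension four and $H$ is simply
connected, $\pi_1(M)=\pi_1(X)=\Lambda$. A connected finite cover of $M$ agrees,
up to a null set, with $\Lambda'\bs H$ for a subgroup $\Lambda'$ of finite
index.
\end{proof}

\section{The full group admits no compactification}\label{S:no}

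Since $\bH$ is isotropic, $\Lambda$ contains a non-trivial unipotent element.
The implication `only if' of Theorem \ref{main} is therefore the case $G=H$ of
the following statement. It rests on a familiar lower bound for periods
(see \cite{Yo}).

\begin{prop}\label{obstruction}
Let $G\subset H$ be a connected semisimple subgroup. Assume that its Lie algebra
contains a nilpotent element $Z\neq0$ such that $\exp Z$ is conjugate in $H$ to
an element of $\Lambda$. Then there is no injective equivariant map from $X$ to
a closed manifold with a smooth action of $G$.
\end{prop}

\begin{proof}
There is a point $x\in X$ which is fixed by $\exp Z$. By the theorem of
Jacobson and Morozov there are $g_n\in G$ with $Z_n=\Ad(g_n)^{-1}Z\to0$. The
curves $s\mapsto xg_n\exp(sZ_n)$ have period one and are not constant. Suppose
that a map as in the statement exists. The images $\sigma_n$ of these curves are
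non-constant orbits of period one for vector fields which tend to zero in the
$C^1$-topology.

For large $n$ the curve $\sigma_n$ lies in one of finitely many coordinate
balls. In the coordinates we have $|\sigma_n''|\le\epsilon_n|\sigma_n'|$ with
$\epsilon_n\to0$, and $\int_0^1\sigma_n'\,ds=0$. Hence
$\max|\sigma_n'|\leq\max|\sigma_n''|\le\epsilon_n\max|\sigma_n'|$, and
$\sigma_n$ is constant. This is a contradiction.
\end{proof}

\begin{rmk}
Every unipotent element of $\SL_n(\R)$ is conjugate to an integral matrix. Thus
$\SL_n(\Z)\bs\SL_n(\R)$ has no compactification for any non-compact connected
semisimple subgroup of $\SL_n(\R)$.
\end{rmk}

\section{The compactified actions are not standard}\label{S:exotic}

Let $X$ be of arithmetic type and let $G=\bH(k_v)$ be a simple factor of $H$ of
real rank at least two. In this section $g\in G$ acts on $X$ from the left by
$g\cdot y=yg^{-1}$. We use two classical theorems.

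The first is the superrigidity theorem of Margulis (\cite{Ma}, Chapter VII; see
also \cite{Mo}, Chapter 16). If $\Gamma\subset G$ is a lattice and
$\rho:\Gamma\to\GL(W)$ is a finite dimensional real representation, then on a
subgroup of finite index $\rho=\pi\kappa$. Here $\pi$ is a continuous
representation of $G$, and $\kappa$ is a homomorphism with dense image in a
compact connected group $B\subset\GL(W)$ which commutes with $\pi(G)$.

The second is the theorem of Ratner \cite{Ra}. Consider the quotient of a
connected Lie group by a discrete subgroup. Every ergodic invariant probability
measure for an $\Ad$-unipotent one-parameter subgroup is the invariant measure
on a closed orbit of a closed connected subgroup. Its use for joinings and
factors is well known (see \cite{Wi}). What we need here is that the
non-compactness of $X$ can be read off from them.

\begin{prop}\label{disjoint}
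Let $\Gamma\subset G$ be a lattice with a compact affine action on
$X_1=\Lambda_1\bs H_1$. Let $\nu$ be a $\Gamma$-invariant probability measure on
$X_1\times X$ which projects to the Haar measure on $X$. Then $\nu$ is a product
measure.
\end{prop}

\begin{proof}
It suffices to show that $\nu$ is invariant under the action of $H$ on the
second factor. We may replace $\Gamma$ by a subgroup of finite index.

We begin by inducing the action on $X_1$. Two lifts of the same element differ
by a left translation, so the automorphisms $\phi$ of Definition \ref{terms}(2)
define a homomorphism $\rho$ from $\Gamma$ to $\Aut(H_1)=\Aut(\hf_1)$, where
$\hf_1$ is the Lie algebra of $H_1$. Write $\rho=\pi\kappa$ as above. The Lie
bracket $\beta\in\operatorname{Hom}(\wedge^2\hf_1,\hf_1)$ is fixed by $\rho$, so
its orbit under $\pi(\Gamma)$ is bounded. The vectors with a bounded orbit form
a subspace on which $\pi(\Gamma)$ preserves an inner product. By Borel's density
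theorem $\pi(G)$ preserves the subspace and the inner product, and so it acts
trivially there. Hence $\pi(G)$ and $B$ fix $\beta$, that is, they act by
automorphisms of $H_1$.

Let $\hat H=H_1\rtimes(G\times B)$. Let $\hat\Lambda\subset\hat H$ consist of
all $(x_0,\gamma,\kappa(\gamma))$ such that $x\mapsto x_0\,\rho(\gamma)(x)$ is a
lift of $\gamma\in\Gamma$. This is a discrete subgroup, and
$$\hat X:=\hat\Lambda\bs\hat H=\Gamma\bs(X_1\times G\times B).$$
The projection $\hat X\to\Gamma\bs G$ is proper. The map
\begin{equation}\label{induce}
(x,g,b,y)\mapsto([x,g,b],\,yg)
\end{equation}
identifies $\Gamma\bs(X_1\times G\times B\times X)$ with $\hat X\times X$. The
measure $\nu\otimes dg\otimes db$ thus gives a probability measure $\hat\nu$ on
$\hat X\times X$, which is invariant under the diagonal right action of $G$. Its
image on $\Gamma\bs G\times X$ is the product $\mu$ of the Haar measures.

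Let $U\subset G$ be a non-trivial unipotent one-parameter subgroup. It is
$\Ad$-unipotent in $\hat H\times H$, and it is mixing for $\mu$. Hence almost
every $U$-ergodic component $\sigma$ of $\hat\nu$ also has the image $\mu$. By
Ratner's theorem $\sigma$ is the invariant measure on a closed orbit $O$ of a
closed connected subgroup $J\subset\hat H\times H$. The projection of $J$ to $H$
has an orbit of full measure in $X$, so it is all of $H$. It follows that
$J_0=J\cap(\{1\}\times H)$ is normal in $H$.

\begin{lemma}\label{notdiscrete}
The group $J_0$ is not discrete.
\end{lemma}

\begin{proof}
Assume that it is. We claim that $O\to\hat X$ is then a proper map. Otherwise
there are points $w_n\in O$ which tend to infinity, while their images
$\hat x_n$ stay in a compact set. As $O$ has finite volume, it cannot contain
infinitely many disjoint embedded copies of a fixed ball of $J$. Hence there
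are $j_n\in J\setminus\{1\}$ with $j_n\to1$ and $w_nj_n=w_n$. The component of
$j_n$ in $\hat H$ fixes $\hat x_n$, so it is trivial for large $n$. Then
$j_n\in J_0$, which contradicts the discreteness. This proves the claim.

Let $\Omega\subset\Gamma\bs G$ be a compact set of positive measure. By the
claim its preimage in $O$ is compact, and so it projects to a compact set
$X_0\subset X$. Then $\mu(\Omega\times(X\setminus X_0))=0$. This is impossible,
because $X$ is not compact.
\end{proof}

By the lemma $J_0$ contains a simple factor of $H$. Since $\Lambda$ is
irreducible, all orbits of this factor on $X$ are dense. The closed set $O$ is
therefore invariant under $\{1\}\times H$. Hence $J\supset\{1\}\times H$, and
$\sigma$ is $H$-invariant.

Thus $\hat\nu$ is $H$-invariant. In view of (\ref{induce}) this means that for
each $h\in H$ the measure $\nu$ is invariant under $ghg^{-1}$ for almost all
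$g\in G$. By continuity the same holds for $g=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exotic}]
Assume first that $G$ is the group of real points of a simply connected
algebraic group. It contains a non-uniform lattice (\cite{Rag}, Chapter XIV).
By the arithmeticity theorem we therefore have $G=\bH(k_0\otimes\R)$, where
$k_0$ is $\Q$ or an imaginary quadratic field, and where $\bH$ is simply
connected, absolutely almost simple and isotropic over $k_0$. Put
$k=k_0(\sqrt[3]{2})$. Then $H=\bH(k\otimes\R)=G\times L$, where $L$ is a complex
group with $\dim_\R L=2\dim_\R G$. The group $K$ contains a torus of dimension
$r$, so (\ref{sphere}) holds with $\F=\C$. Choose a torsion-free arithmetic
subgroup $\Lambda\subset\bH(k)$ and let $M$ be the manifold of Proposition
\ref{closed}.

As a measure space with an action of $G$, the manifold $M$ is isomorphic to $X$.
Hence the action is mixing. For a lattice $\Gamma$ the disjointness is
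Proposition \ref{disjoint}, and for $\Gamma=G$ it follows by restriction to a
lattice.

A general $G$ is the quotient of a group as above by a finite central subgroup.
This subgroup acts freely on $M$, since $\Lambda$ is torsion-free and embeds in
the first factor of $H$. We divide $M$ by it. Mixing and disjointness pass to
the quotient.

Finally, suppose that the action of $\Gamma$ on $M$ is measurably isomorphic to
a standard action, with base $C\bs X_1$. Then $C\bs X_1$, with some invariant
measure, is a common factor of $X_1$ and $M$. The relatively independent joining
over this factor is a product measure only if the factor is trivial. The
standard action is then isometric, which is incompatible with mixing.
\end{proof}

\subsection{Final remarks}

\par{\bf 1.} The conjecture of Gromov and Zimmer (see \cite{F1}) concerns
actions which preserve a volume and a rigid geometric structure, such as an
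affine connection. The actions of Proposition \ref{closed} preserve no smooth
affine connection $\nabla$, for the following reason.

The coefficients of $\nabla$ in a left invariant frame on $X$ would be
polynomial along the orbits of a unipotent subgroup of $G$. By recurrence and
ergodicity they are constant. Hence a basis $Z_1,\dots,Z_N$ of right invariant
vector fields on $H$ consists of infinitesimal affine transformations. Let
$\sigma:[0,1]\to M$ be a smooth path which leaves $X$ only at time $1$, and lift
$\sigma|_{[0,1)}$ to $H$. Along $\sigma$ the first jets of the $Z_i$ satisfy a
linear differential equation with bounded coefficients (see \cite{KN}, Chapter
VI, Section 2), so the $Z_i$ have limits at time $1$. The volume spanned by the
$Z_i$ is constant, as $H$ is unimodular, so these limits form a basis. The
lifted path then has finite length in a right invariant metric and converges in
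$H$. This contradicts $\sigma(1)\notin X$.

\par{\bf 2.} If $\Lambda$ acts on a closed manifold $T$ and preserves a volume,
then $\Lambda\bs(G\times Y\times T)$ is a closed manifold with a
volume-preserving action of $G$. Thus, as far as the action of $G$ is concerned,
induction from $\Lambda$ to $H$ produces actions on closed manifolds just as it
does for a cocompact lattice.

\par{\bf 3.} Theorem \ref{main} gives compactifications for all subgroups of a
proper connected normal subgroup of $H$, and Proposition \ref{obstruction}
excludes many others. We have no criterion for an arbitrary subgroup. In
particular we do not know whether the action of a lattice of $\SL_n(\R)$ on
$\SL_n(\Z)\bs\SL_n(\R)$ can have a compactification.

\begin{thebibliography}{99}

\bibitem{Be} E.~J. Benveniste, \emph{Rigidity and deformations of lattice
actions preserving geometric structures}, Thesis, University of Chicago, 1996.

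\bibitem{Bo} A. Borel, \emph{Introduction aux groupes arithm\'etiques},
Hermann, Paris, 1969.

\bibitem{BJ} A. Borel and L. Ji, \emph{Compactifications of symmetric and
locally symmetric spaces}, Birkh\"auser, Boston, 2006.

\bibitem{BS} A. Borel and J.-P. Serre, \emph{Corners and arithmetic groups},
Comment. Math. Helv. {\bf 48} (1973), 436--491.

\bibitem{DSVX} D. Damjanovi\'c, R. Spatzier, K. Vinhage and D. Xu, \emph{The
Zimmer program for partially hyperbolic actions}, arXiv:2211.08195.

\bibitem{DJ} M. Davis and T. Januszkiewicz, \emph{Convex polytopes, Coxeter
orbifolds and torus actions}, Duke Math. J. {\bf 62} (1991), 417--451.

\bibitem{F1} D. Fisher, \emph{Groups acting on manifolds: around the Zimmer
program}, in: Geometry, rigidity, and group actions, Univ. Chicago Press, 2011,
72--157; arXiv:0809.4849.

\bibitem{F2} D. Fisher, \emph{Deformations of group actions}, Trans. Amer.
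Math. Soc. {\bf 360} (2008), 491--505.

\bibitem{HM} R. Howe and C.~C. Moore, \emph{Asymptotic properties of unitary
representations}, J. Funct. Anal. {\bf 32} (1979), 72--96.

\bibitem{KL} A. Katok and J. Lewis, \emph{Global rigidity results for lattice
actions on tori and new examples of volume-preserving actions}, Israel J. Math.
{\bf 93} (1996), 253--280.

\bibitem{KN} S. Kobayashi and K. Nomizu, \emph{Foundations of differential
geometry I}, Interscience, New York, 1963.

\bibitem{Le} E. Lerman, \emph{Symplectic cuts}, Math. Res. Lett. {\bf 2}
(1995), 247--258.

\bibitem{LZ} A. Lubotzky and R.~J. Zimmer, \emph{Arithmetic structure of
fundamental groups and actions of semisimple Lie groups}, Topology {\bf 40}
(2001), 851--869.

\bibitem{Ma} G.~A. Margulis, \emph{Discrete subgroups of semisimple Lie
groups}, Springer, Berlin, 1991.

\bibitem{Mo} D.~W. Morris, \emph{Introduction to arithmetic groups}, Deductive
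Press, 2015.

\bibitem{Rag} M.~S. Raghunathan, \emph{Discrete subgroups of Lie groups},
Springer, Berlin, 1972.

\bibitem{Ra} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of
Math. {\bf 134} (1991), 545--607.

\bibitem{RW} F. Rodriguez Hertz and Z. Wang, \emph{Real-analytic actions of
higher-rank lattices preserving an ergodic volume}, arXiv:2611.27557.

\bibitem{Wi} D. Witte, \emph{Measurable quotients of unipotent translations on
homogeneous spaces}, Trans. Amer. Math. Soc. {\bf 345} (1994), 577--594.

\bibitem{Yo} J.~A. Yorke, \emph{Periods of periodic solutions and the Lipschitz
constant}, Proc. Amer. Math. Soc. {\bf 22} (1969), 509--512.

\bibitem{Z} R.~J. Zimmer, \emph{Actions of semisimple groups and discrete
subgroups}, Proc. Int. Congress of Mathematicians (Berkeley, 1986), Amer. Math.
Soc., 1987, 1247--1258.

\end{thebibliography}

\end{document}
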